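\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\bbE{\mathbb{E}}
\def\bbZ{\mathbb{Z}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\bM{\mathbf{M}}
\def\bh{\mathbf{h}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cR{\mathcal{R}}
\def\oG{\overline{G}}
\def\tB{\widetilde{B}}
\def\sd{\mathsf{d}}
\def\sF{\mathsf{F}}
\def\sff{\mathsf{f}}
\def\rad{\operatorname{rad}}
\def\Tr{\operatorname{Tr}}

\title[Magnetization exponents of the random-bond ferromagnet]{Magnetization exponents of the random-bond Ising ferromagnet above four dimensions}
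\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quenched Ising ferromagnet on $\bbZ^d$ with bounded i.i.d.\ couplings of large but fixed range. This includes the bond-diluted model. In every dimension $d>4$, we show that the magnetization is comparable to the solution of Landau's equation of state on both sides of the critical point. In particular, the spontaneous magnetization vanishes like $(\beta-\beta_c)^{1/2}$ and the critical isotherm is of order $h^{1/3}$, as the Harris criterion predicts.

The proof compares the model with a subcritical model that has the same couplings. We show that the local susceptibility of the subcritical model is self-averaging uniformly up to criticality, despite the presence of Griffiths regions. Convexity of the free energy carries this information across the critical point, where it yields a finite-size criterion for long-range order.
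\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $d\ge5$ and $L\ge1$ be integers, and write $\Lambda_R=[-R,R]^d\cap\bbZ^d$. A \emph{bond} is a pair $\{u,v\}\subset\bbZ^d$ with $0<\|u-v\|_\infty\le L$, so each site lies in $\Delta=|\Lambda_L|-1$ bonds. Fix $b\ge1$, and attach to the bonds i.i.d.\ variables $\zeta_e$ with
\begin{equation}\label{e:law}
 0\le\zeta_e\le b,\qquad \bbE\zeta_e=1.
\end{equation}
Set $J_e=\zeta_e/\Delta$, and $J_{uv}=0$ if $\{u,v\}$ is not a bond. For finite $H\subset\bbZ^d$, $\beta\ge0$ and fields $\bh=(h_x)\ge0$, the random-bond Ising ferromagnet has partition function
\[
 Z_H(\beta,\bh)=\sum_{\sigma\in\{\pm1\}^H}\exp\Big(\beta\sum_{\{u,v\}\subset H}J_{uv}\sigma_u\sigma_v+\sum_{x\in H}h_x\sigma_x\Big).
\]
Let $\la\cdot\ra^H_{\beta,\bh}$ be its Gibbs average. We drop $H$ for the limit $H\uparrow\bbZ^d$, and write $h$ for a constant field. The quenched magnetization, spontaneous magnetization and susceptibility are
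\[
 M(\beta,h)=\bbE\la\sigma_0\ra_{\beta,h},\qquad M^*(\beta)=\lim_{h\downarrow0}M(\beta,h),\qquad \chi(\beta)=\sum_x\bbE\la\sigma_0\sigma_x\ra_{\beta,0}.
\]
The critical point is $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$.

A basic question about disordered systems is whether disorder changes the critical exponents. The criterion of Harris \cite{Har74} predicts that weak bond disorder does not do so when the correlation length exponent of the pure model exceeds $2/d$. For the Ising model this covers all $d>4$. There the pure model has spontaneous magnetization of order $(\beta-\beta_c)^{1/2}$ and critical isotherm of order $h^{1/3}$ \cite{AF86,ABF87}, so the same laws should hold with random couplings. The proofs for the pure model use translation invariance at essentially every step. With disorder, the critical system contains arbitrarily large regions that are locally in the ordered phase \cite{Gri69}, and the local magnetization is not uniformly comparable to its mean.

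\textbf{We prove the predicted laws for both magnetization exponents, including the one in the ordered phase, in every dimension $d>4$ once the range is large.}
To our knowledge, neither exponent was previously known for a finite-range Ising model on $\bbZ^d$, $d\ge3$, with nonconstant i.i.d.\ couplings.

For $h>0$, let $\mathfrak m(\beta,h)$ be the positive solution of Landau's equation
\[
 \mathfrak m^3=(\beta-\beta_c)\,\mathfrak m+h.
\]
We write $f\asymp g$ if $cg\le f\le Cg$ for constants $c,C>0$ depending only on $d$.

\begin{thm}[Equation of state]\label{t:main}
Let $d\ge5$ and $b\ge1$. There is $L_0(d,b)$ such that for all $L\ge L_0$ and every law satisfying \eqref{e:law}, we have $\beta_c\in[1,2)$ and
\[
 M(\beta,h)\asymp\mathfrak m(\beta,h)\qquad\text{for all }0\le\beta\le2,\ 0<h\le\tfrac12.
\]
In particular, the following hold.
\begin{enumerate}[label=(\alph*)]
\item $M^*(\beta)=0$ for $\beta\le\beta_c$, and $M^*(\beta)\asymp(\beta-\beta_c)^{1/2}$ for $\beta_c<\beta\le2$.
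\item $M(\beta_c,h)\asymp h^{1/3}$ for $0<h\le\frac12$.
\end{enumerate}
\end{thm}

\begin{rmk}
The range $L$ stays fixed as $(\beta,h)\to(\beta_c,0)$, and $\beta_c$ is the critical point of the disordered model itself. We do not treat nearest-neighbor interactions, and we prove bounds up to constants rather than asymptotics.
\end{rmk}

\subsection{Applications of the main result}

\begin{ex}[Bond dilution]
Fix $p\in(0,1)$, and let $\zeta_e=1/p$ with probability $p$ and $\zeta_e=0$ otherwise. This is the Ising model on a Bernoulli bond percolation configuration. Theorem~\ref{t:main} applies for every $p$ once $L$ is large. The model with all bonds present orders at $\beta=p(1+o_L(1))$, by Theorem~\ref{t:main} and Proposition~\ref{p:sub} with $\zeta\equiv1$. Since $\beta_c\ge1$, large undiluted boxes are well inside their ordered phase at $\beta_c$.
\end{ex}

\begin{ex}[Random-cluster model in a random medium]
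By the Edwards--Sokal coupling, $M^*(\beta)$ is the averaged probability that the origin lies in an infinite cluster of the wired FK--Ising model with edge parameters $1-e^{-2\beta J_e}$. Theorem~\ref{t:main} shows that this probability becomes positive exactly above the point where the mean cluster size diverges, and that it grows like a square root.
\end{ex}

\subsection{Proof method: comparison with a subcritical model}

All of our estimates at $(\beta,h)$ come from the zero-field model with the same couplings at some $\beta'<\beta_c$. For the first theorem below, the comparison is made by differential inequalities. The second needs a different argument and is the main step of the paper. Both hold under the hypotheses of Theorem~\ref{t:main}.

\begin{thm}[Bounds in a field]\label{t:field}
For all $\beta\ge0$ and $0<h\le\frac12$,
\[
 M(\beta,h)\le C\big((\beta-\beta_c)_+^{1/2}+h^{1/3}\big).
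\]
If $\beta\le\beta_c$, then $M(\beta,h)\asymp\min\{h/(\beta_c-\beta),\,h^{1/3}\}$.
\end{thm}

\begin{thm}[Long-range order]\label{t:order}
There are $c,\tau_0>0$, depending only on $d$, such that $M^*(\beta_c+11\tau)\ge c\sqrt\tau$ for all $0<\tau\le\tau_0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The bound on $\beta_c$ is part of Proposition~\ref{p:sub}. For $\beta\le\beta_c$ we have $\mathfrak m\asymp\min\{h/(\beta_c-\beta),h^{1/3}\}$, and for $\beta\ge\beta_c$ we have $\mathfrak m\asymp(\beta-\beta_c)^{1/2}+h^{1/3}$. Since $M$ increases in both arguments, Theorems~\ref{t:field} and \ref{t:order} give the result.
\end{proof}

\subsection{Related work}

For the pure nearest-neighbor model in $d>4$, the susceptibility exponent was found by Aizenman \cite{Aiz82}, and the magnetization exponents by Aizenman and Fern\'andez \cite{AF86}. The mean-field lower bounds on the magnetization hold in every dimension \cite{ABF87,DT16}. Their proofs compare the magnetization at a pivotal site with that at the origin, which is not possible in a random environment. For pure spread-out models, the required bubble condition follows from Sakai's lace expansion \cite{Sak07}, or from the recent work of Duminil-Copin, Markar, Panis and Slade \cite{DMPS26}.

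Our bootstrap in \S\ref{ss:boot} follows the scheme of \cite{DMPS26}: the normalized two-point function is viewed as the step of an effective random walk, and is controlled by a finite-difference upper bound and a differential lower bound. Lemma~\ref{l:avg}(a) is a disorder-averaged version of the upper bound used there. We give a self-contained $\ell^p$ version of the bootstrap, since our lower bound is only available after summing over space.

Rigorous results on the critical behavior of random ferromagnets are scarcer. The phase boundary was studied in \cite{ACCN87}, and a general lower bound on the correlation length exponent was proved in \cite{CCFS86}. Mean-field exponents are known on locally tree-like random graphs \cite{DGH14}, and the Harris criterion is well understood for pinning models \cite{Gia11}. In the marginal dimension $d=2$, the recent preprint \cite{OAI26} obtains quenched $\mathrm{SLE}_3$ limits at weak disorder. Coarse graining for the random-cluster model was developed by Pisztora \cite{Pis96} and extended to random media by Wouts \cite{Wou08}, assuming percolation in slabs. Our final step is a coarse graining of this type, carried out at the scale of the correlation length. The use of convexity to equate the energies of two states is in the spirit of Lebowitz \cite{Leb77}.

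\section{Proof overview}

\subsection{Notation and standard tools}\label{ss:tools}

Constants $c,C$ depend only on $d$. The symbol $\eps$ denotes a quantity depending only on $(d,b,L)$ that tends to $0$ as $L\to\infty$. All three may change from line to line, and $L$ is always large.

Let $D$ be the uniform distribution on $\Lambda_L\setminus\{0\}$, so that $\bbE J_{uv}=D(v-u)$. Write $G^H_\beta(x,y)=\la\sigma_x\sigma_y\ra^H_{\beta,0}$ and $\oG^H_\beta=\bbE G^H_\beta$. In infinite volume, put $\oG_\beta(x)=\oG_\beta(0,x)$ and
\[
 \chi_x=\sum_yG_\beta(x,y),\qquad B_x=\sum_{y\ne x}G_\beta(x,y)^2,\qquad \tB_x=\sum_{u,v}G_\beta(x,u)J_{uv}G_\beta(v,x).
\]
These are random, and $\chi=\bbE\chi_0$. For $\beta<\beta_c$, the \emph{effective step} and its length scale are
\[
 P_\beta=D*\oG_\beta/\chi(\beta),\qquad \xi(\beta)^2=\sum_xx_1^2P_\beta(x).
\]
A prime always means evaluation at $\beta'$; for instance $\chi'=\chi(\beta')$. Functions on $H$ are extended by zero, and $\|\cdot\|$, $(\cdot,\cdot)$ refer to $\ell^2(\bbZ^d)$. In matrix products, $D$ and $P_\beta$ stand for the corresponding convolution operators. Finally, set
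\[
 \cE(\beta,\bh)=\bbE\sum_{u,v\in H}J_{uv}\la\sigma_u\sigma_v\ra^H_{\beta,\bh},\qquad \bM_x(\beta,\bh)=\bbE\la\sigma_x\ra^H_{\beta,\bh}.
\]
The convex function $\bbE\log Z_H$ has gradient $(\frac12\cE,\bM)$. Hence
\begin{equation}\label{e:convex}
 \tfrac12(\beta-\beta')\big(\cE(\beta,\bh)-\cE(\beta',\bh')\big)\ge\big(\bh'-\bh,\ \bM(\beta,\bh)-\bM(\beta',\bh')\big).
\end{equation}

We use the following classical results.
\begin{itemize}
\item \emph{Griffiths' inequalities.} Correlations $\la\sigma_A\ra$ are nonnegative, increase in all couplings and fields, and satisfy $\la\sigma_A\sigma_{A'}\ra\ge\la\sigma_A\ra\la\sigma_{A'}\ra$. By the GHS inequality, $\la\sigma_x\ra$ is concave in $h\ge0$.
\item \emph{The tree diagram bound} \cite{Aiz82}. In zero field, with $\la\cdot\,;\cdot\ra$ denoting covariance,
\begin{equation}\label{e:tree}
 \la\sigma_x\sigma_y;\sigma_u\sigma_v\ra\ge G(x,u)G(y,v)+G(x,v)G(y,u)-2\sum_zG(x,z)G(y,z)G(u,z)G(v,z).
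\end{equation}
\item \emph{Harris' inequality} \cite{Har60}. Let $\psi\ge0$ be nonincreasing in each coupling from a set $E$, and let $X\ge0$ be a nondecreasing function of the couplings in $E$ alone. Then
\begin{equation}\label{e:harris}
 \bbE[\psi X]\le\bbE\psi\cdot\bbE X.
\end{equation}
\item \emph{The Edwards--Sokal coupling} \cite{Gri06}. In zero field, $\sigma$ is obtained by giving independent uniform signs to the clusters of a free FK configuration $\omega$. The law of $\omega$ satisfies the FKG lattice condition. A constant field $h$ reweights this law by the increasing function $\prod_\cC\cosh(h|\cC|)$, and gives the sign of a cluster $\cC$ mean $\tanh(h|\cC|)$.
\item \emph{Domination by product measures} \cite{LSS97}. A site percolation on $\bbZ^d$ with a given range of dependence dominates Bernoulli percolation of any given density less than $1$, provided its marginals are close enough to $1$.
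\end{itemize}
The switching lemma is recalled in \S\ref{ss:currents}.

\subsection{Below the critical point}

The diagrammatic inequalities of the pure model hold for each realization of the couplings. To average them, we need to know that moments of $\chi_0$ are comparable to powers of $\chi$.

Expand each factor of $\chi_0$ into paths. Each path carries a factor $1/Z$, which we never evaluate; we only use that it can be grouped into a decreasing function of the couplings. By \eqref{e:harris}, paths that share no bond then decouple. Shared bonds produce a weak attraction, and the naive expansion in shared bonds diverges, because $k$ of them can be visited in $k!$ orders. This is how Griffiths regions appear in the expansion. We remove the divergence as follows: when a path has made too many contacts in a ball, we discard it up to its last exit from a larger ball. The remaining contacts are so sparse that the sum over orders costs only $C^k$.

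\subsection{Above the critical point}

Let $\beta-\beta_c\asymp\tau$, and let $H$ be a box of side comparable to $\xi(\beta_c-\tau)$. Take $\beta'=\beta_c-s\tau$ with $s$ large, and consider the zero-field block spin $Y=P'*\sigma$. Let $\bM$ be the magnetization profile in a field $h\ll\tau^{3/2}$. Up to errors $O(\tau|H|/s)$, we prove the chain
\[
 \|\bM\|^2\le\cE(\beta,h)-\cE(\beta',0)\le\cE(\beta,0)-\cE(\beta',0)\le\bbE\la\|P'*Y\|^2\ra\le\bbE\la\|Y\|^2\ra\le\|P'*\bM\|^2\le\|\bM\|^2.
\]
Every step is therefore nearly an equality. So $|Y|$ is close to $P'*\bM$, which is of order $\sqrt\tau$, and $Y$ is barely changed by smoothing. A domain wall in $Y$ would lose about $\tau|H|/\sqrt s$ under smoothing, which is more than the error allows. Hence $Y$ has essentially one sign, and the box has a unique large FK cluster. These clusters are then glued by a percolation argument.

\subsection*{Organization of the paper}
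\begin{itemize}
\item \S\ref{s:proof} proves Theorems~\ref{t:field} and \ref{t:order} from four inputs.
\item \S\ref{s:corr} proves the correlation inequalities.
\item \S\ref{s:mom} bounds moments of the local susceptibility under a bootstrap hypothesis.
\item \S\ref{s:sub} closes the bootstrap and proves the remaining inputs.
\end{itemize}

\section{Proof of the magnetization bounds}\label{s:proof}

\subsection{Inputs to the proof}

The first input holds at all temperatures. The other three concern $\beta<\beta_c$. Throughout, $H$ is finite.

\begin{lem}[Proved in \S\ref{s:corr}]\label{l:avg}
Let $0\le\beta'\le\beta$ and $0<h\le1$.
\begin{enumerate}[label=(\alph*)]
\item Entrywise, $\oG^H_\beta\le\oG^H_{\beta'}+(\beta-\beta')\,\oG^H_{\beta'}D\,\oG^H_\beta$.
\item With $\bM=\bM(\beta,h)$, we have $\bbE\la\sigma_x\sigma_y\ra^H_{\beta,h}\le\bM_x\bM_y+T(x,y)$, where $T\ge0$ and $\sum_yT(x,y)\le3\bM_x/h$.
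\item $h/M(\beta,h)\ge h/M(\beta',h)-(\beta-\beta')$.
\end{enumerate}
\end{lem}

\begin{ppn}[Proved in \S\ref{s:mom} and \S\ref{ss:boot}]\label{p:sub}
We have $1\le\beta_c\le1+\eps$, the function $\chi$ is continuous on $[0,\beta_c)$, and $\xi(0)\asymp L$. For $0\le\beta'\le\beta<\beta_c$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item $1\le(\beta_c-\beta)\chi\le1+\eps$ and $\chi\|P_\beta\|\le\eps$.
\item $\bbE\chi_0^8\le(1+\eps)\chi^8$ and $\bbE B_0^4+\bbE\tB_0^4\le\eps$.
\item $(\chi/\chi')^{0.9}\le(\xi/\xi')^2\le(\chi/\chi')^{1.1}$ and $\sum_x|x|^4P_\beta(x)\le C\xi^4$.
\item $1-|\widehat P_\beta(k)|\ge c\min\{1,\xi^2|k|^2\}$ for $k\in[-\pi,\pi]^d$.
\end{enumerate}
\end{ppn}

\begin{lem}[Proved in \S\ref{ss:loc}]\label{l:loc}
For $\beta<\beta_c$ and $R>0$, we have $\sum_y\oG^{\Lambda_R}_\beta(0,y)\ge(1-C\xi^4/R^4)\chi$.
\end{lem}

\begin{lem}[Proved in \S\ref{ss:resp}]\label{l:resp}
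Let $\beta<\beta_c$ and $h>0$.
\begin{enumerate}[label=(\alph*)]
\item $h\sum_y\oG^H_\beta(x,y)-h^3\chi^4\le\bM_x(\beta,h)\le h\chi$.
\item $M(\beta,h)\le h\chi-\frac14h^3\chi^4+h^5\chi^7$.
\item If $0\le h_x\le h$ for all $x$, then $\cE(\beta,\bh)\ge\cE(\beta,0)+\|\bM(\beta,\bh)\|^2-(\eps+\chi^{-1})(h\chi)^2|H|$.
\end{enumerate}
\end{lem}

\subsection{Bounds in a field}

\begin{proof}[Proof of Theorem~\ref{t:field}]
Let $X^{-1}=\max\{250(\beta-\beta_c)_+,(4h)^{2/3}\}$. For the upper bound we may assume $X\ge1$, since $M\le1$. Choose $\beta'$ with $\chi'=X$, and let $h_1=\frac14X^{-3/2}\ge h$. Lemma~\ref{l:resp}(b) gives $M(\beta',h_1)\le(1-\frac3{256})h_1X$, so $h_1/M(\beta',h_1)\ge1.01/X$. The point $\beta_1=\beta_c+0.004/X$ satisfies $\beta_1\ge\beta$ and $\beta_1-\beta'\le1.005/X$. By Lemma~\ref{l:avg}(c),
\[
 M(\beta,h)\le M(\beta_1,h_1)\le200h_1X=50X^{-1/2}.
\]
Now let $\beta\le\beta_c$. Lemma~\ref{l:resp}(a) gives $M\le h\chi$. Choose $\beta'\le\beta$ with $\chi'=\min\{\chi(\beta),(2h^2)^{-1/3}\}$. The same lemma gives $M(\beta,h)\ge M(\beta',h)\ge h\chi'/2$. Proposition~\ref{p:sub}(a) completes the proof.
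\end{proof}

\subsection{Two estimates on block spins}

Let $\bE$ denote expectation over the couplings and the zero-field Edwards--Sokal pair $(\omega,\sigma)$ in $H$ at inverse temperature $\beta$. In this subsection $\beta'<\beta_c$, $\beta'\le\beta\le2$, and $P=P_{\beta'}$. The first lemma says that an increase in energy must be carried by block spins.

\begin{lem}\label{l:up}
If $\lambda=(\beta-\beta')\chi'\le15$, then
\[
 \cE(\beta,0)-\cE(\beta',0)\le(1+\eps)\lambda^4\,\bE\|P*P*\sigma\|^2+\eps|H|/\chi'.
\]
\end{lem}

\begin{proof}
Write $\Gamma=\oG^H_\beta$ and $\Gamma'=\oG^H_{\beta'}$. For a bond $\{u,v\}$ we have $G^H_\beta(u,v)=(a+t)/(1+at)$. Here $t=\tanh(\beta J_{uv})\le\eps$, and $a$ is the same correlation with the bond deleted, which is independent of $J_{uv}$. The partial derivatives in $a$ and $t$ lie in $[1-\eps,1]$ and $[0,1]$, respectively. Therefore
\[
 \bbE\big[J_{uv}(G^H_\beta-G^H_{\beta'})(u,v)\big]\le(1+\eps)D(v-u)(\Gamma-\Gamma')(u,v)+(\beta-\beta')\bbE J_{uv}^2.
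\]
Summing gives $\cE(\beta,0)-\cE(\beta',0)\le(1+\eps)\Tr D(\Gamma-\Gamma')+\eps|H|/\chi'$.

By Lemma~\ref{l:avg}(a), $\Gamma\le\Gamma'+\lambda P\Gamma$ entrywise. Iterating,
\[
 \Gamma-\Gamma'\le\sum_{j=1}^3\lambda^jP^j\Gamma'+\lambda^4P^4\Gamma.
\]
For $j\ge1$, Proposition~\ref{p:sub}(a) gives
\[
 \Tr DP^j\Gamma'\le|H|\chi'P^{*(j+1)}(0)\le|H|\chi'\|P\|^2\le\eps|H|/\chi'.
\]
Finally, $\Tr DP^4\Gamma=\bE(P^2\sigma,DP^2\sigma)\le\bE\|P^2\sigma\|^2$.
\end{proof}

The second lemma bounds block spins by a deterministic profile. For $0<h\le1$, let $\cC_x$ be the cluster of $x$ in $\omega$, and define
\begin{equation}\label{e:Yg}
\begin{gathered}
 n_x=\tanh(h|\cC_x|),\qquad Y=P*\sigma,\qquad g=P*\bM(\beta,h),\\
 \cR=(P*n-g)_++|P*(\sigma(1-n))|.
\end{gathered}
\end{equation}
Splitting $\sigma=\sigma n+\sigma(1-n)$ shows that $|Y|\le g+\cR$ pointwise.

\begin{lem}\label{l:dom}
We have $\bE\|\cR\|^2\le8\|P\|^2\,|H|\,M(\beta,h)/h$.
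\end{lem}

\begin{proof}
Let $\bE_h$ be the analogue of $\bE$ in the field $h$, so that $n_x=\bE_h[\sigma_x\mid J,\omega]$. The function $\|(P*n-g)_+\|^2$ is increasing in $\omega$. By the FKG and Jensen inequalities and Lemma~\ref{l:avg}(b),
\[
 \bE\|(P*n-g)_+\|^2\le\bE_h\|P*(\sigma-\bM)\|^2\le\sum_{x,y}(P*P)(x-y)T(x,y)\le3\|P\|^2|H|M/h.
\]
Since $z(1-\tanh z)^2\le\tanh z$ for $z\ge0$, and $\bE n_x\le\bM_x$, we also have
\[
 \bE\|P*(\sigma(1-n))\|^2\le\|P\|^2\sum_{x\in H}\bE\big[|\cC_x|(1-n_x)^2\big]\le\|P\|^2|H|M/h.\qedhere
\]
\end{proof}

\subsection{Order in a box}

We choose a large constant $K$, and then a large constant $s$, both depending only on $d$. We then take $L$ so large that every $\eps$ below is at most $s^{-5}$. For the rest of this section, $c$ and $C$ do not depend on $s$. Let $0<\tau\le\tau_0=s^{-2}$, and set
\[
 h=\tau^{3/2}/s,\qquad I=[\beta_c+10\tau,\beta_c+11\tau],\qquad \ell=2\lceil K\xi(\beta_c-\tau)\rceil.
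\]
For $\beta\in I$ and $\beta_c-s\tau\le\beta'<\beta_c$, Theorem~\ref{t:field}, Lemma~\ref{l:dom} and the bound $\|P\|^2\le\eps(s\tau)^2$ give
\begin{equation}\label{e:R}
 M(\beta,h)\le C\sqrt\tau,\qquad \bE\|\cR\|^2\le C\eps s^3\tau|H|\le C\tau|H|/s^2.
\end{equation}

\begin{lem}\label{l:pos}
If $\beta\in I$ and $x+\Lambda_\ell\subset H$, then $\bM_x(\beta,h)\ge c\sqrt\tau$.
\end{lem}

\begin{proof}
First take $H=\Lambda_{\ell/2}$. Let $\beta'=\beta_c-\tau$, $h_1=\frac14(\chi')^{-3/2}$ and $\bM'=\bM(\beta',h_1)$. Apply Lemma~\ref{l:loc} with $R=\sqrt K\xi'$ at all $x$ with $x+\Lambda_R\subset H$. For large $K$, this gives $\sum_{x,y}\oG^H_{\beta'}(x,y)\ge0.99\chi'|H|$. By Lemma~\ref{l:resp}(a),
\[
 0.9\,h_1\chi'|H|\le\sum_x\bM'_x\le h_1\chi'|H|.
\]
Here $\lambda=(\beta-\beta')\chi'\in[11,13]$. Use \eqref{e:convex} with $\bh=0$ and $\bh'=h_1$, then Lemma~\ref{l:resp}(c) and Cauchy--Schwarz:
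\[
 \cE(\beta,0)-\cE(\beta',0)\ge\Big(0.81-\frac2\lambda-\eps-\tau\Big)(h_1\chi')^2|H|\ge c\tau|H|.
\]
Lemma~\ref{l:up} now gives $\bE\|Y\|^2\ge c\tau|H|$. Since $|Y|\le g+\cR$, \eqref{e:R} implies that $\|\bM(\beta,h)\|^2\ge\|g\|^2\ge c\tau|H|$ for large $s$. So $\bM_{x_0}(\beta,h)\ge c\sqrt\tau$ for some $x_0\in\Lambda_{\ell/2}$. As $\Lambda_{\ell/2}\subset x_0+\Lambda_\ell$, the lemma follows from monotonicity in the domain and translation invariance of the law of $J$.
\end{proof}

The difference $\cE(\beta,h)-\cE(\beta,0)$ is nonnegative. It is the $\beta$-derivative of $2\,\bbE\log(Z_H(\beta,h)/Z_H(\beta,0))$, which lies in $[0,2h|H|M(\beta,h)]$. Its integral over $I$ is thus at most $C\tau^2|H|/s$. We may therefore fix $\beta\in I$ such that
\begin{equation}\label{e:pigeon}
 \cE(\beta,h)-\cE(\beta,0)\le C\tau|H|/s\qquad\text{for both }H=\Lambda_{3\ell}\text{ and }H=\Lambda_{7\ell}.
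\end{equation}

\begin{ppn}[Finite-size criterion]\label{p:box}
There is $c_1>0$, not depending on $s$, such that at this $\beta$ each of the following events has probability at least $1-Cs^{-1/6}$.
\begin{enumerate}[label=(\alph*)]
\item The FK configuration in $\Lambda_{3\ell}$ has a cluster with at least $c_1\sqrt\tau\ell^d$ sites.
\item The FK configuration in $\Lambda_{7\ell}$ has at most one cluster with at least $c_1\sqrt\tau\ell^d$ sites in $\Lambda_{4\ell}$.
\end{enumerate}
\end{ppn}

\begin{proof}
Let $N\in\{1,5\}$, $U=\Lambda_{N\ell}$, $H=\Lambda_{(N+2)\ell}$ and $\eta=\tau|H|/s$. We use \eqref{e:Yg} with $\beta'=\beta_c-s\tau$, and write $\bM=\bM(\beta,h)$. Chebyshev's inequality gives $P(\Lambda_\ell)\ge\frac12$. So by Lemma~\ref{l:pos} and \eqref{e:R},
\begin{equation}\label{e:g}
 g_x\asymp\sqrt\tau\qquad\text{for all }x\in U.
\end{equation}

\emph{Step 1: the chain of inequalities.}
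Put $\bh'=h+(\beta-\beta')\bM\le Cs\tau^{3/2}$ and $\bM'=\bM(\beta',\bh')$. Note that $1/\chi'\asymp s\tau\le1/s$. By \eqref{e:convex} and Lemma~\ref{l:resp}(c),
\[
 \cE(\beta,h)-\cE(\beta',0)\ge2(\bM,\bM-\bM')+\|\bM'\|^2-C\eta\ge\|\bM\|^2-C\eta.
\]
Combine this with \eqref{e:pigeon} and Lemma~\ref{l:up}, where now $\lambda\le1+C/s$. Using $\|g\|^2\le\|\bM\|^2\le Cs\eta$ and $\bE\|\cR\|^2\le C\eta/s$, we obtain
\begin{equation}\label{e:chain}
 \|g\|^2-C\eta\le\bE\|P*Y\|^2\le\bE\|Y\|^2\le\bE\|g+\cR\|^2\le\|g\|^2+C\eta.
\end{equation}
Since $(g+\cR-|Y|)^2\le(g+\cR)^2-Y^2$ pointwise, it follows that
\begin{equation}\label{e:modulus}
 \bE\big\|\,|Y|-g\big\|^2\le C\eta.
\end{equation}
If $z\in\Lambda_{\xi'}$, Proposition~\ref{p:sub}(d) gives $|e^{ik\cdot z}-1|^2\le C(1-\widehat P(k)^2)$. By Parseval's identity and \eqref{e:chain},
\begin{equation}\label{e:shift}
 \bE\|Y(\cdot+z)-Y\|^2\le C\eta.
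\end{equation}

\emph{Step 2: the sign of $Y$ is nearly constant.}
Let $\varsigma_x\in\{\pm1\}$ be the sign of $Y_x$. If $\varsigma_x\ne\varsigma_{x+z}$, then $g_x\le\big|g_x-|Y_x|\big|+|Y_{x+z}-Y_x|$. Let $\mathcal N(z)$ be the number of $x$ such that $x,x+z\in U$ and $\varsigma_x\ne\varsigma_{x+z}$. By \eqref{e:g}, \eqref{e:modulus} and \eqref{e:shift}, $\bE\mathcal N(z)\le C|U|/s$ for $z\in\Lambda_{\xi'}$.

By Proposition~\ref{p:sub}(c), $\ell/\xi'\le Cs^{2/3}$. So any $z\in U-U$ is a sum of at most $Cs^{2/3}$ vectors in $\Lambda_{\xi'}$ whose partial sums are monotone in each coordinate. The corresponding path from $x$ to $x+z$ stays in $U$. Hence $\bE\mathcal N(z)\le Cs^{-1/3}|U|$ for all $z$. Summing over $z$, we see that the less frequent sign occupies at most $Cs^{-1/3}|U|$ sites of $U$ in expectation. Let $\Theta=\sum_{x\in U}g_x\asymp\sqrt\tau\ell^d$. By \eqref{e:g}, \eqref{e:modulus} and Cauchy--Schwarz,
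\begin{equation}\label{e:onesign}
 \bE\Big|\sum_{x\in U}Y_x\Big|\ge(1-Cs^{-1/3})\Theta.
\end{equation}

\emph{Step 3: one cluster dominates.}
Give a cluster $\cC$ with sign $\sigma_\cC$ the weight
\[
 \mu_\cC=\tanh(h|\cC|)\sum_{x\in\cC}(P*\mathbf 1_U)(x).
\]
Let $S_1=\sum_\cC\mu_\cC$ and $S_2=\bE[\,|\sum_\cC\sigma_\cC\mu_\cC|\mid\omega]\le S_1$. By \eqref{e:Yg},
\[
 S_1\le\Theta+\sum_{x\in U}\cR_x,\qquad \Big|\sum_{x\in U}Y_x-\sum_\cC\sigma_\cC\mu_\cC\Big|\le\sum_{x\in U}\cR_x,
\]
and $\bE\sum_{x\in U}\cR_x\le C\Theta/s$ by \eqref{e:R}. With \eqref{e:onesign}, this yields
\[
 \bE|S_1-\Theta|+\bE(S_1-S_2)\le Cs^{-1/3}\Theta.
\]
Moreover $S_2^2\le\sum_\cC\mu_\cC^2\le S_1\max_\cC\mu_\cC$, so $S_1-\max_\cC\mu_\cC\le2(S_1-S_2)$. By Markov's inequality, with probability at least $1-Cs^{-1/6}$, one cluster has weight at least $\Theta/2$ and the others have total weight at most $s^{-1/6}\Theta$.

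For $N=1$ this proves (a), because $\mu_\cC\le|\cC|$. For $N=5$, let $\cC$ have at least $c_1\sqrt\tau\ell^d$ sites in $\Lambda_{4\ell}$. Proposition~\ref{p:sub}(a,c) and $d\ge5$ give
\[
 h|\cC|\ge c_1\tau^2\ell^d/s\ge cL^d\tau^{2-0.45d}/s\ge1.
\]
Also $P*\mathbf 1_U\ge\frac12$ on $\Lambda_{4\ell}$. Thus $\mu_\cC\ge c\Theta>s^{-1/6}\Theta$, which proves (b).
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{t:order}]
Enumerate the bonds of $\bbZ^d$, and attach to them independent uniform variables. For each finite $H$, sample the free FK configuration $\omega^H$ one bond at a time in this order, opening a bond when its uniform variable is below its conditional probability of being open. By the FKG lattice condition, $\omega^H$ is increasing in $H$. It depends only on the couplings and uniform variables inside $H$. Let $\omega=\bigcup_H\omega^H$.

Call $z\in\bbZ^d$ \emph{good} if the translates by $\ell z$ of both events in Proposition~\ref{p:box} occur, for $\omega^{\ell z+\Lambda_{3\ell}}$ and $\omega^{\ell z+\Lambda_{7\ell}}$ respectively. Suppose that $z$ and a nearest neighbor of $z$ are good. Their two clusters from (a) lie in $\ell z+\Lambda_{4\ell}$, so by (b) they are connected in $\omega$.

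The good sites form a percolation with range of dependence $14$ and marginals at least $1-Cs^{-1/6}$. For large $s$, with probability at least $\frac12$ the origin lies in an infinite cluster of good sites. On this event, at least $c_1\sqrt\tau\ell^d$ sites of $\Lambda_{3\ell}$ lie in an infinite cluster of $\omega$. Hence some site $x$ does so with probability at least $c\sqrt\tau$. For every $h_1>0$ and every $H\ni x$, the FKG inequality gives $M(\beta,h_1)\ge\bE\tanh(h_1|\cC_x(\omega^H)|)$. Letting $H\uparrow\bbZ^d$ and then $h_1\downarrow0$, we conclude that $M^*(\beta_c+11\tau)\ge M^*(\beta)\ge c\sqrt\tau$.
\end{proof}

\section{Correlation inequalities}\label{s:corr}

In this section $H$ is finite and is omitted from the notation. We write $m_x=\la\sigma_x\ra$.

\subsection{Path expansion}\label{ss:paths}

We use a form of the backbone expansion of \cite{Aiz82,AF86}. To make the paths self-avoiding, we first split each site into vertices of degree at most three, a standard device going back to Fisher \cite{Fis66}.

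Replace each site $x$ by a path $x^0,x^1,\dots,x^{\Delta+1}$, its \emph{fiber}, with edge weights $t_e=1$. Join $x^1$ to a new leaf $x^*$ by an edge of weight $\tanh h_x$. Fix a bijection $j:\Lambda_L\setminus\{0\}\to\{2,\dots,\Delta+1\}$. The bond $\{u,v\}$ joins $u^{j(v-u)}$ to $v^{j(u-v)}$, with weight $t_{uv}=\tanh(\beta J_{uv})$. Only the bonds have random weights.

For a vertex set $V$, let $Z_V^A$ be the total weight of the edge sets that do not touch $V$ and whose unstarred vertices of odd degree form the set $A$. Put $Z_V=Z_V^\emptyset$. Then $Z_V^A/Z_V=\la\sigma_A\ra_V$ is a correlation of the ferromagnet with weight $\prod_{aa'}(1+t_{aa'}\sigma_a\sigma_{a'})$ on the graph with $V$ deleted, where starred spins equal $1$. For $V=\emptyset$ this is the original model. Define
\[
 w_V(V')=Z_{V\cup V'}/Z_V,\qquad \rho_V(\gamma)=t(\gamma)\,w_V(\gamma),
\]
where $\gamma$ is a self-avoiding path outside $V$ and $t(\gamma)$ is the product of its edge weights. We omit the subscript when $V=\emptyset$. These weights have two properties.

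\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $w_V(V')$ is at most $1$ and is nonincreasing in every $t_e$. Also $w_V(V'\cup V'')=w_V(V')w_{V\cup V'}(V'')$.
\item\label{P2} $\sum_{\gamma:a\to a'}\rho_V(\gamma)\le\la\sigma_a\sigma_{a'}\ra_V$. Likewise $\sum_{\gamma:a\to*}\rho_V(\gamma)\le\la\sigma_a\ra_V$, where $*$ stands for any starred leaf. For $V=\emptyset$, $a=x^0$ and $a'=y^0$, the second bound is an equality, and so is the first in zero field.
\end{enumerate}

For \ref{P1}, note that $\partial_{t_e}\log Z_V$ vanishes if $e$ touches $V$. Otherwise it equals $a_e/(1+t_ea_e)$, where $a_e$ is the correlation across $e$ after deleting $e$ and $V$. This decreases as $V$ grows. For \ref{P2}, $Z_V\rho_V(\gamma)$ is the total weight of those edge sets with the prescribed odd vertices that have $\gamma$ as a component. The leaf $x^0$, if odd, is always the end of a path component, because all degrees are at most three.

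\begin{proof}[Proof of Lemma~\ref{l:avg}(a)]
We have $t_e-t'_e\le(\beta-\beta')J_e$ on bonds, and $w\le w'$ by \ref{P1}. Telescoping $t(\gamma)-t'(\gamma)$ along $\gamma$ gives
\begin{equation}\label{e:telescope}
 \rho_V(\gamma)\le\rho'_V(\gamma)+(\beta-\beta')\sum_{\gamma=\gamma_1\circ(u,v)\circ\gamma_2}\rho'_V(\gamma_1)\,J_{uv}\,\rho_{V\cup\gamma_1}(\gamma_2),
\end{equation}
where the sum is over the bonds $(u,v)$ of $\gamma$. Take $V=\emptyset$ and sum over $\gamma:x^0\to y^0$. By \ref{P2}, the sum over $\gamma_2$ is at most a two-point function with $\gamma_1$ deleted. This is an increasing function of the couplings that do not touch $\gamma_1$, and has mean at most $\oG_\beta(v,y)$. The factor $\rho'(\gamma_1)$ is nonincreasing in those couplings and in $J_{uv}$. By \eqref{e:harris}, the expected contribution of $(\gamma_1,u,v)$ is at most $\bbE\rho'(\gamma_1)\,D(v-u)\oG_\beta(v,y)$. Now sum over $\gamma_1$ using \ref{P2}.
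\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:avg}(b)]
For $x\ne y$, the path starting at $x^0$ ends at $y^0$ or at a starred leaf. Thus
\[
 \la\sigma_x\sigma_y\ra=\sum_{\gamma:x^0\to y^0}\rho(\gamma)+\sum_{\gamma:x^0\to*}\rho(\gamma)\la\sigma_{y^0}\ra_\gamma.
\]
By \eqref{e:harris}, the second sum has mean at most $\bM_x\bM_y$. Let $T(x,y)$ be the mean of the first, and let $T(x,x)=1$. Changing the last vertex of a path from $y^0$ to $y^*$ multiplies $\rho$ by $\tanh h$. Hence $\sum_{y\ne x}T(x,y)\le\bM_x/\tanh h$. Since $\bM_x\ge\tanh h\ge2h/3$, the claim follows.
\end{proof}

Cutting a path from $u^0$ where it first leaves its fiber also gives the usual mean-field bound
\begin{equation}\label{e:mf}
 m_u\le h_u+\beta\sum_vJ_{uv}m_v.
\end{equation}

\subsection{Random currents}\label{ss:currents}

We return to the original graph, and add a ghost $\mathfrak g$ joined to each $x$ with coupling $h_x$. A current $\mathbf n$ assigns a nonnegative integer to each edge. Its weight is $\prod_eK_e^{\mathbf n_e}/\mathbf n_e!$, where $K_e$ is $\beta J_e$ or $h_x$, and its sources are the vertices of odd degree. The switching lemma \cite{GHS70,Aiz82} concerns the weighted sum of any function of $\mathbf n_1+\mathbf n_2$. It states that summing over pairs with sources $(A,\{x,y\})$ is the same as summing over pairs with sources $(A\triangle\{x,y\},\emptyset)$ for which $x$ and $y$ are connected in $\mathbf n_1+\mathbf n_2$.

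\begin{proof}[Proof of Lemma~\ref{l:avg}(c)]
By switching, $\la\sigma_0;\sigma_u\sigma_v\ra$ is the normalized weight of pairs with sources $(\{0,\mathfrak g\}\triangle\{u,v\},\emptyset)$ in which the cluster $S$ of $0$ avoids $\mathfrak g$. This cluster contains exactly one of $u,v$. Conditioning on it,
\[
 \partial_\beta m_0=\sum_{u,v}\ \sum_{S\ni0,u;\ S\not\ni v}\pi_u(S)\,J_{uv}\la\sigma_v\ra^{H\setminus S},\qquad \sum_S\pi_u(S)=\la\sigma_0;\sigma_u\ra.
\]
Here $\pi_u(S)$ is the normalized weight of pairs with sources $(\{0\}\triangle\{u\},\emptyset)$ in which the cluster of $0$ is $S\subset H$. It equals $(Z_{H\setminus S}(\beta,h)/Z_H(\beta,h))^2$ times a function of the couplings inside $S$. By Griffiths' inequalities it is nonincreasing in all other couplings. So \eqref{e:harris} and the GHS inequality give
\[
 \partial_\beta\bM_0\le M\,\partial_h\bM_0\le M\,\bM_0/h.
\]
Integrate this bound on $\partial_\beta\log\bM_0$ and let $H\uparrow\bbZ^d$. We find that $M$ is Lipschitz in $\beta$, with $\partial_\beta M\le M^2/h$. This is the claim.
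\end{proof}

The remaining inequalities hold for each fixed choice of couplings. In the next lemma, $G$, $\chi_x$ and $B_x$ are the zero-field quantities in $H$.

\begin{lem}\label{l:quenched}
For any fields $\bh\ge0$,
\begin{equation}\label{e:trunc}
 G(x,y)-\sum_zm_z^2\,G(x,z)G(z,y)\le\la\sigma_x;\sigma_y\ra\le G(x,y).
\end{equation}
If $h_x\le h$ for all $x$, then $m_x\le h\chi_x$. For a constant field $h$,
\begin{align}
 m_x&\ge h\chi_x-\tfrac13h^3\sum_zG(x,z)\chi_z^3,\label{e:mlow}\\
 \sum_xm_x&\le\sum_z\Big(h\chi_z-\tfrac13h^3\chi_z^4+h^3\chi_z^4B_z+\tfrac35h^5\chi_z^7\Big).\label{e:mup}
\end{align}
\end{lem}

\begin{proof}
Let $\bP$ be the law of two independent sourceless currents, and let $\cA\subset H$ be the set of sites that their sum connects to $\mathfrak g$. For $A\subset H$, let $G^{-A}$ be the zero-field two-point function in $H\setminus A$. The switching lemma and conditioning on $\cA$ give the standard identities
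\begin{equation}\label{e:ghost}
 \bP(z\in\cA)=m_z^2,\qquad \la\sigma_x;\sigma_y\ra=\sum_A\bP(\cA=A)\,G^{-A}(x,y).
\end{equation}
The upper bound in \eqref{e:trunc} follows.

Conditioning the zero-field model on $\sigma_z=1$ produces a model on $H\setminus\{z\}$ with nonnegative fields. Its magnetization is $G(z,\cdot)$, and its covariance is $G(x,y)-G(x,z)G(z,y)$. The upper bound in \eqref{e:trunc} for this model gives $(G-G^{-\{z\}})(x,y)\le G(x,z)G(z,y)$. Deleting sites one at a time,
\begin{equation}\label{e:delete}
 (G-G^{-A})(x,y)\le\sum_{z\in A}G(x,z)G(z,y).
\end{equation}
With \eqref{e:ghost}, this proves the lower bound in \eqref{e:trunc}. Integrating \eqref{e:trunc} in the field gives $m_x\le h\chi_x$, and then \eqref{e:mlow}.

We turn to \eqref{e:mup}. The lower bound in \eqref{e:trunc} for the conditioned model gives
\[
 \sum_{x,y}(G-G^{-\{z\}})(x,y)\ge\chi_z^2-\sum_{y\ne z}G(z,y)^2\chi_y^2.
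\]
Delete the sites of $A$ one at a time. After a set $A'$ has been deleted, \eqref{e:delete} shows that the squared susceptibility at $z$ is at least $\chi_z^2-2\chi_z\sum_{y\in A'}G(z,y)\chi_y$. Hence
\begin{equation}\label{e:incl}
 \sum_{x,y}(G-G^{-A})(x,y)\ge\sum_{z\in A}\Big(\chi_z^2-\sum_{y\ne z}G(z,y)^2\chi_y^2\Big)-\sum_{y,z\in A,\ y\ne z}\chi_zG(z,y)\chi_y.
\end{equation}

To average this over $A=\cA$, we bound $\bP(y,z\in\cA)$. Let $S$ be the cluster of $y$. Let $X=\la\sigma_z\ra^{H\setminus S}$ if $\mathfrak g,z\notin S$, and $X=0$ otherwise. By switching, $X$ has mean $m_z-\la\sigma_y\sigma_z\ra m_y$ and second moment $\bP(z\in\cA,\,y\notin\cA)$. Jensen's inequality and \eqref{e:trunc} give
\[
 \bP(y,z\in\cA)\le2m_ym_z\la\sigma_y\sigma_z\ra\le2h^2\chi_y\chi_zG(y,z)+2h^4\chi_y^2\chi_z^2.
\]
Also, by \eqref{e:mlow}, $h^2\chi_z^2\ge m_z^2\ge h^2\chi_z^2-h^4\chi_z\sum_yG(z,y)\chi_y^3$. So \eqref{e:ghost} and \eqref{e:incl} imply
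\begin{align*}
 \sum_z\chi_z-\partial_h\sum_xm_x&\ge h^2\sum_z\chi_z^4-3h^2\sum_{y\ne z}\chi_y^2G(y,z)^2\chi_z^2-3h^4\sum_{y,z}\chi_y^3G(y,z)\chi_z^3\\
 &\ge\sum_z\big(h^2\chi_z^4-3h^2\chi_z^4B_z-3h^4\chi_z^7\big),
\end{align*}
where the last step is the AM--GM inequality. Integrating in $h$ proves \eqref{e:mup}.
\end{proof}

\section{Moments of the local susceptibility}\label{s:mom}

Define $1<p<q<2$ by
\[
 1-\frac1p=\frac6{5d},\qquad 1-\frac1q=\frac{12}{5d}.
\]
The inequality $q<2$ holds because $d\ge5$. In this section we prove Proposition~\ref{p:sub}(b) under a bootstrap hypothesis.

\begin{ppn}\label{p:mom}
Suppose that $\beta_*\in[\frac12,2]$ satisfies $\beta_*<\beta_c$ and
\begin{equation}\label{e:hyp}
 \|\oG_{\beta_*}-\delta_0\|_q\le1/L.
\end{equation}
Then $\bbE\chi_0^8\le(1+\eps)\chi^8$ and $\bbE B_0^4+\bbE\tB_0^4\le\eps$ for all $\beta\le\beta_*$.
\end{ppn}

We work in zero field in a finite set $H$, with the expansion of \S\ref{ss:paths}. The bounds will be in terms of the infinite-volume function $\oG=\oG_\beta$, so they pass to the limit $H\uparrow\bbZ^d$. Every bond has weight at most $\kappa=2b/\Delta$.

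By the Griffiths and Harris inequalities, $\oG_{\beta_*}(x+y)\ge\oG_{\beta_*}(x)\oG_{\beta_*}(y)$. The formula
\[
 \oG_{\beta_*}(x-y)=\Delta^{-2\sd(x,y)}
\]
therefore defines a translation-invariant pseudometric $\sd$. In this section, balls and diameters refer to $\sd$. Bonds have length at most $1$, since $\bbE\tanh(J_e/2)\ge\Delta^{-2}$. By \eqref{e:hyp}, $\sum_x\oG_{\beta_*}(x)^q\le2$. So a ball of radius $R$ has at most $2\Delta^{4R}$ sites, and for large $L$,
\begin{equation}\label{e:weighted}
 \sum_x\oG(x)^2e^{\sd(0,x)}\le2.
\end{equation}

\subsection{Skeletons}

Let $E$ be a set of bonds and $\gamma$ a path from $0^0$ to $x^0$. Put $N_j=200j^3$ for $j\ge1$. Follow $\gamma$ from its start. Whenever it crosses a bond of $E$, from site $u$ to site $v$, record this bond as a \emph{mark} with \emph{head} $v$. Then find the largest $j\ge1$, if there is one, for which the ball of radius $j$ around $v$ contains at least $N_j$ of the heads recorded so far, counted with multiplicity. If $j$ exists, make a \emph{jump of index $j$}: move to the last vertex of $\gamma$ whose site is within distance $2j$ of $v$, ignoring the part in between. Continue from there.

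If there are $k$ marks, the parts followed are $k+1$ vertex-disjoint \emph{segments} $\gamma_0,\dots,\gamma_k$, which use no bond of $E$. The segments, marks and jump indices form the \emph{skeleton} of $\gamma$ relative to $E$.

\begin{lem}\label{l:skel}
Consider a skeleton with $k$ marks, and let $V$ be the vertex set of its segments.
\begin{enumerate}[label=(\alph*)]
\item For $j\ge1$, a set of diameter at most $j$ contains at most $N_j$ heads.
\item The indices of the jumps sum to at most $k/100$.
\item The paths with this skeleton have total $\rho$-weight at most $(3\kappa)^k\,w(V)\prod_{l=0}^kt(\gamma_l)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) When the $N_j$-th head in the set is recorded, a jump of index at least $j$ occurs. No later head lies in the set.

(b) Two heads that trigger jumps of index $j$ are more than $2j$ apart. So the balls of radius $j$ around such heads are disjoint, and each contains at least $N_j$ heads. There are thus at most $k/N_j$ jumps of index $j$, and $\sum_jj/N_j<1/100$.

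(c) Fix the edge by which $\gamma$ enters each of $\gamma_1,\dots,\gamma_k$; there are at most $3^k$ choices. In an edge set that has $\gamma$ as a component, the edges touching $V$ are now determined. Their weight is at most $\kappa^k\prod_lt(\gamma_l)$. The other edges avoid $V$ and have a determined set $A$ of odd vertices, so their total weight is at most $Z_V^A\le Z_V$.
\end{proof}

Call a finite set $S$ of bonds \emph{sparse} if, for each integer $R\ge1$, every ball of radius $R$ meets at most $8N_{2R+2}$ of its bonds. By Lemma~\ref{l:skel}(a), the marks of eight skeletons form a sparse set. An \emph{ordering} of $S$ is a list $(u_1,v_1),\dots,(u_k,v_k)$ of its bonds with orientations, and we set $v_0=0$. For sparse $S$,
\begin{equation}\label{e:orders}
 \sum_{\text{orderings}}\ \prod_{l=1}^ke^{-\sd(v_{l-1},v_l)}\le\Big(\sum_{R\ge1}16N_{2R+2}\,e^{1-R}\Big)^k=C^k.
\end{equation}

A \emph{pattern} of length $k$ consists of integers $j_1,\dots,j_k\ge0$ with sum at most $k/100$ and, for each $j_l\ge1$, a position in a fiber and an offset $y_l$ with $\sd(0,y_l)\le2j_l$. We put $y_l=0$ if $j_l=0$ or $l=0$. A given $j_l\ge1$ allows at most $2\Delta^{8j_l}(\Delta+2)\le\Delta^{10j_l}$ choices. So there are at most $4^k\Delta^{k/10}$ patterns. For sparse $S$ with $|S|=k$, define
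\[
 \sF(S,x)=(3\kappa)^k\sum_{\text{patterns}}\ \sum_{\text{orderings}}\ \Big(\prod_{l=1}^k\oG(u_l-v_{l-1}-y_{l-1})\Big)\,\oG(x-v_k-y_k).
\]
Let $\sff(S)$ be the same expression without the factor $\oG(x-v_k-y_k)$. Both are zero if $S$ is not sparse. Note that $\sF(\emptyset,\cdot)=\oG$.

\begin{lem}\label{l:expand}
For all sites $x_1,\dots,x_8$,
\[
 \bbE\prod_{i=1}^8G(0,x_i)\le\sum_{S_1,\dots,S_8}\ \prod_{i=1}^8\sF(S_i,x_i),
\]
where the sum is over finite sets of bonds such that no bond lies in exactly one $S_i$.
\end{lem}

\begin{proof}
Expand each factor into paths. Define the skeleton of path $i$ relative to the set of bonds on the segments of paths $1,\dots,i-1$. Apply Lemma~\ref{l:skel}(c) to each path, with the couplings fixed. Segments of different paths share no bond.

Let $S_i$ consist of the marks of path $i$, together with the marks of later paths that lie on its segments. Each $S_i$ is sparse, and every mark lies in at least two of them. Cut the segments of path $i$ at those later marks, bounding the weight of each cut bond by $\kappa$. This leaves $|S_i|+1$ vertex-disjoint \emph{pieces}, with the same vertex set as before. By Lemma~\ref{l:skel}(b), their endpoints are specified by an ordering of $S_i$ and a pattern.

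Fix these data for all $i$. It remains to bound the sum over pieces of
\[
 \bbE\Big[\prod_{i=1}^8w(\text{pieces of path }i)\prod_{\text{pieces }\gamma}t(\gamma)\Big].
\]
We keep only two constraints: pieces of the same path are vertex-disjoint, and pieces of different paths share no bond. Fix all pieces but one, $\gamma$, which runs from $a$ to $a'$. Let $V$ be the vertex set of the other pieces of its path, and let $E$ be the set of bonds on all other pieces. By \ref{P1}, the factor depending on $\gamma$ is $\rho_V(\gamma)$, and it can only increase if the couplings in $E$ are set to zero. By \ref{P2}, its sum over $\gamma$ is at most
\[
 X=\la\sigma_a\sigma_{a'}\ra_V\big|_{J_E=0}.
\]
This is an increasing function of the couplings outside $E$, and all remaining factors are nonincreasing in those couplings. By \eqref{e:harris} we may replace $X$ by its mean, which is at most $\oG$ evaluated at the difference of the sites of $a'$ and $a$. Removing the pieces one at a time proves the lemma.
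\end{proof}

\subsection{Summing the expansion}

\begin{proof}[Proof of Proposition~\ref{p:mom}]
By Cauchy--Schwarz and \eqref{e:orders}, if $|S|=k$ then
\[
 \sff(S)^2\le(C\kappa^2\Delta^{1/10})^k\sum_{\text{patterns}}\ \sum_{\text{orderings}}\ \prod_{l=1}^k\oG(u_l-v_{l-1}-y_{l-1})^2e^{\sd(v_{l-1},v_l)}.
\]
We have $\sd(v_{l-1},v_l)\le\sd(0,y_{l-1})+\sd(v_{l-1}+y_{l-1},u_l)+1$ and $\sum_l\sd(0,y_l)\le k$. Sum over $v_k,u_k,\dots,v_1,u_1$ in this order, using \eqref{e:weighted}. This gives
\[
 \sum_{|S|=k}\sff(S)^2\le(C\kappa^2\Delta^{6/5})^k\le(Cb^2\Delta^{-4/5})^k,
\]
and therefore
\begin{equation}\label{e:fsum}
 \sum_{S\ne\emptyset}2^{8|S|}\sff(S)^2\le\eps.
\end{equation}

Next, for any $\phi\ge0$, the sum over the tuples in Lemma~\ref{l:expand} satisfies
\begin{equation}\label{e:finner}
 \sum_{S_1,\dots,S_8}\ \prod_{i=1}^8\phi(S_i)\le\Big(\sum_S2^{8|S|}\phi(S)^2\Big)^4.
\end{equation}
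This is a case of the generalized H\"older inequality (cf.\ \cite{Fin92}). To check it, for each $T\subset\{1,\dots,8\}$ with $|T|\ge2$, take as a variable the set of bonds that lie in $S_i$ exactly when $i\in T$. View $\phi(S_i)$ as a function of the variables with $T\ni i$, equal to zero unless they are disjoint. Each variable occurs in at least two factors. Sum the variables one at a time, using Cauchy--Schwarz on two factors and $\|\cdot\|_\infty\le\|\cdot\|_2$ on the others. This bounds the sum by the product of the $\ell^2$ norms of the factors. Each $S$ arises from at most $2^{8|S|}$ values of the variables, which proves \eqref{e:finner}.

Sum Lemma~\ref{l:expand} over all $x_i$, and take $\phi(S)=\|\sF(S,\cdot)\|_1=\chi\,\sff(S)$. By \eqref{e:fsum} and \eqref{e:finner}, $\bbE\chi_0^8\le(1+\eps)\chi^8$.

For $B_0^4$, sum instead over $x_{2i-1}=x_{2i}\ne0$, and apply Cauchy--Schwarz in each of the four sites. We may then take $\phi(S)$ to be the $\ell^2$ norm of $\sF(S,\cdot)$ on $\bbZ^d\setminus\{0\}$. By \eqref{e:hyp}, $\phi(\emptyset)\le1/L$ and $\phi(S)\le2\sff(S)$. Hence $\bbE B_0^4\le\eps$.

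Finally, the matrix $J$ has entries at most $b/\Delta$ and operator norm at most $b$. So $\tB_0\le2b(B_0/\Delta)^{1/2}+bB_0$, and $\bbE\tB_0^4\le\eps$.
\end{proof}

\section{The subcritical phase}\label{s:sub}

\subsection{Closing the bootstrap}\label{ss:boot}

\begin{proof}[Proof of Proposition~\ref{p:sub}]
Iterate Lemma~\ref{l:avg}(a) and let $H\uparrow\bbZ^d$. If $0\le(\beta-\beta')\chi'<1$, this gives
\begin{equation}\label{e:series}
 \oG_\beta\le\sum_{n\ge0}(\beta-\beta')^n(D*\oG_{\beta'})^{*n}*\oG_{\beta'}.
\end{equation}
It follows that $(\beta_c-\beta)\chi\ge1$, and in particular that $\beta_c\ge1$. It also follows that $\oG_\beta$ has finite moments for $\beta<\beta_c$, and is locally Lipschitz in $\beta$ in the $\ell^1$ norm with weight $1+|x|^4$. Derivatives below exist almost everywhere. Taking $\beta'=0$ in \eqref{e:series} shows that $\|\oG_{1/2}-\delta_0\|_q\le\|D\|_q\le CL^{-12/5}$. So \eqref{e:hyp} holds at $\beta_*=\frac12$.

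Assume now that $\beta_*$ satisfies the hypotheses of Proposition~\ref{p:mom}, and consider $\beta\le\beta_*$.

\emph{Step 1: growth of $\chi$.}
By Fatou's lemma and \eqref{e:tree},
\[
 \partial_\beta\chi\ge\bbE\sum_{u,v}G(0,u)J_{uv}\chi_v-\bbE\sum_zG(0,z)\tB_z\chi_z=\sum_v\bbE[\chi_0J_{0v}\chi_v]-\bbE[\chi_0^2\tB_0].
\]
The equality uses translation invariance of the law of $J$. The first term is at least $\chi^2$ by Harris' inequality, since its three factors are increasing. The second is at most $\eps\chi^2$ by Proposition~\ref{p:mom}. Thus
\begin{equation}\label{e:chi}
 \partial_\beta\chi\ge(1-\eps)\chi^2,
\end{equation}
which forces $\beta_*\le1+\eps$.

Change variables to $r=\int_0^\beta\chi$, and let a dot denote $\partial_r$. The function $F=D*\oG=\chi P$ satisfies $0\le\partial_\beta F\le F*F$ by \eqref{e:series}. Write $\partial_\beta F=\chi^2(P*P-Q)$. Then $0\le Q\le P*P$, and $\|Q\|_1\le\eps$ by \eqref{e:chi}. We obtain
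\begin{equation}\label{e:flow}
 \dot P=P*P-P-Q+\|Q\|_1P,\qquad \dot\chi/\chi=1-\|Q\|_1.
\end{equation}

\emph{Step 2: moments of $P$.}
The distribution $P$ has all the symmetries of the cube. Let $\mu_4=\sum_xx_1^4P(x)$. At $r=0$ we have $P=D$, so $\xi\asymp L$ and $\mu_4\le10\xi^4$. The fourth moment of a coordinate under $P*P$ is $2\mu_4+6\xi^4$. As long as $\mu_4\le12\xi^4$, Cauchy--Schwarz gives $\sum_xx_1^2Q(x)\le\eps\xi^2$. Hence
\[
 |\partial_r\log\xi^2-1|\le\eps,\qquad \partial_r\log\mu_4\le1+\eps+6\xi^4/\mu_4.
\]
The ratio $\mu_4/\xi^4$ therefore decreases whenever it lies in $[10,12]$, so it never exceeds $10$. This proves (c) on $[0,\beta_*]$.

\emph{Step 3: the Fourier transform of $P$.}
Let $c_0=1/(2d)$. By Step 2 and Taylor's theorem,
\[
 \tfrac14\xi^2|k|^2\le1-\widehat P(k)\le\tfrac12\xi^2|k|^2\qquad\text{if }\xi|k|\le c_0.
\]
Since $(\Delta\widehat D+1)/(\Delta+1)$ is a product of normalized Dirichlet kernels, we also have $|\widehat D(k)|\le\min\{1-c,\,C/(L|k|)\}$ if $\xi(0)|k|\ge c_0$.

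Fix $k$, and let $r_k\ge0$ be the first time at which $\xi|k|\ge c_0$, if there is one. In either case above, $|\widehat P(k)|\le1-c$ at time $r_k$. While this bound holds, \eqref{e:flow} gives $\partial_r|\widehat P|\le-c|\widehat P|+\eps$. So the bound persists, which proves (d). Moreover $|\widehat P|$ decays exponentially in $r-r_k$ up to an error $\eps$, while $\partial_r\log\xi\le1$. Thus
\begin{equation}\label{e:decay}
 |\widehat P(k)|\le C(\xi|k|)^{-c}+\eps.
\end{equation}

\emph{Step 4: the $\ell^p$ norm of $P$.}
Let $\Pi$ be the uniform distribution on $\Lambda_{a\xi}$, for a small constant $a$. Then $|1-\widehat\Pi(k)|\le Ca\xi|k|$. Convolution with $P-P*\Pi$ has norm at most $2$ on $\ell^1$. By \eqref{e:decay}, its norm on $\ell^2$ is as small as we like when $a$ is small and $L$ is large. By Riesz--Thorin interpolation, we can fix $a=a(d)$ so that its norm on $\ell^p$ is at most $\frac1{10}$. Hence
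\[
 \|P*P\|_p\le\tfrac1{10}\|P\|_p+\|\Pi\|_p\le\tfrac1{10}\|P\|_p+C\xi^{-6/5}.
\]
Since $Q\ge0$, \eqref{e:flow} gives $\partial_r\|P\|_p\le\|P*P\|_p-(1-\eps)\|P\|_p$. So $y=\xi^{6/5}\|P\|_p$ satisfies $\dot y\le-y/5+C$. As $y\le C$ at $r=0$, we conclude that $\|P\|_p\le C\xi^{-6/5}$.

\emph{Step 5: conclusion.}
Young's inequality gives $\|\dot F\|_q\le\chi\|P\|_p^2$. Since $\chi\le e^r$ and $\xi^2\ge cL^2e^{0.9r}$,
\[
 \|F\|_q\le\|D\|_q+CL^{-12/5}\int_0^\infty e^{r-1.08r}\,dr\le CL^{-12/5}.
\]
Lemma~\ref{l:avg}(a) with $\beta'=0$ gives $\oG-\delta_0\le\beta F$. So \eqref{e:hyp} holds at $\beta_*$ with $1/(2L)$ in place of $1/L$, and we saw that $\beta_*\le1+\eps$. By continuity, the hypotheses of Proposition~\ref{p:mom} hold for every $\beta_*\in[\frac12,\beta_c)$, and $\beta_c\le1+\eps$.

This proves (b)--(d), and $\chi\|P\|\le\|F\|_q\le\eps$. Finally, $\chi\to\infty$ as $\beta\uparrow\beta_c$, so integrating \eqref{e:chi} up to $\beta_c$ gives $(\beta_c-\beta)\chi\le1+\eps$.
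\end{proof}

\subsection{Localization}\label{ss:loc}

\begin{proof}[Proof of Lemma~\ref{l:loc}]
Fix a finite $H\supset\Lambda_R$. Let $\rad(\gamma)$ be the largest Euclidean distance from the first site of $\gamma$ to another of its sites. Define
\[
 W(\beta)=\sup\ \bbE\Big[\psi\sum_y\sum_{\gamma:a\to y^j}\rho_V(\gamma)\rad(\gamma)^4\Big].
\]
The supremum is over vertex sets $V$, fiber vertices $a\notin V$, positions $j$, and bounded $\psi\ge0$ with mean $1$ that are nonincreasing in the couplings not touching $V$. Since the graph is finite, $W$ is finite and Lipschitz, and $W(0)=0$.

Let $x$ be the site of $a$, and insert \eqref{e:telescope}. For $\gamma=\gamma_1\circ(u,v)\circ\gamma_2$,
\[
 \rad(\gamma)^4\le\rad(\gamma_1)^4+C|v-x|^4+1.1\rad(\gamma_2)^4.
\]
Up to normalization, $\psi\rho'_V(\gamma_1)J_{uv}$ is an admissible weight for $V\cup\gamma_1$. By \eqref{e:harris}, its mean is at most $D(v-u)\bbE[\psi\rho'_V(\gamma_1)]$. The sum over $\gamma_2$ therefore contributes a factor at most $W(\beta)$ in the third term. By \ref{P2} and \eqref{e:harris}, it contributes at most $\chi$ in the first two.

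For fixed $v-u$, the path $\gamma_1$ ends at a fixed position in its fiber. So the sum over $u$ and $\gamma_1$ in the first term is at most $W(\beta')$. In the other two terms, the sum over $\gamma_1$ is at most $\oG_{\beta'}(u-x)$. With Proposition~\ref{p:sub}(c), we get
\[
 W(\beta)\le W(\beta')+(\beta-\beta')\big[\chi W(\beta')+C(\xi')^4\chi'\chi+1.1\chi'W(\beta)\big].
\]
In the variable $r$ of \S\ref{ss:boot}, this says that $\dot W\le2.1W+C\xi^4\chi$. Since $\partial_r\log(\xi^4\chi)\ge2.7$, it follows that $W\le C\xi^4\chi$, uniformly in $H$.

By \ref{P1} and \ref{P2}, the paths from $0^0$ to $y^0$ whose sites stay in $\Lambda_R$ contribute at most $G^{\Lambda_R}(0,y)$ to $G^H(0,y)$. All other paths have radius greater than $R$. Hence $\sum_y(\oG^H-\oG^{\Lambda_R})(0,y)\le W/R^4$. Let $H\uparrow\bbZ^d$.
\end{proof}

\subsection{Response to a field}\label{ss:resp}

\begin{proof}[Proof of Lemma~\ref{l:resp}]
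We average the inequalities of Lemma~\ref{l:quenched}, bounding the finite-volume quantities in the error terms by their infinite-volume versions.

(a) The upper bound is the mean of $m_x\le h\chi_x$. The lower bound follows from \eqref{e:mlow}, because $\bbE\sum_zG(x,z)\chi_z^3=\bbE\chi_0^4\le2\chi^4$.

(b) Take expectations in \eqref{e:mup} with $H=\Lambda_n$, divide by $|H|$, and let $n\to\infty$. By monotone convergence,
\[
 M\le h\chi-\tfrac13h^3\,\bbE\chi_0^4+h^3\,\bbE[\chi_0^4B_0]+\tfrac35h^5\,\bbE\chi_0^7.
\]
Jensen's inequality gives $\bbE\chi_0^4\ge\chi^4$. Proposition~\ref{p:sub}(b) and H\"older's inequality give $\bbE[\chi_0^4B_0]\le\eps\chi^4$ and $\bbE\chi_0^7\le(1+\eps)\chi^7$.

(c) By \eqref{e:trunc} and \eqref{e:mf},
\[
 \sum_{u,v\in H}J_{uv}\big(\la\sigma_u\sigma_v\ra-G^H(u,v)\big)\ge\sum_{u,v\in H}J_{uv}m_um_v-\sum_{z\in H}m_z^2\tB_z\ge\frac1{\beta_c}\sum_{u\in H}m_u(m_u-h)-h^2\sum_{z\in H}\chi_z^2\tB_z.
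\]
Take expectations, and use $\bbE m_u^2\ge\bM_u^2$, $\bM_u\le h\chi$, $1\le\beta_c\le1+\eps$ and $\bbE[\chi_0^2\tB_0]\le\eps\chi^2$.
\end{proof}

\end{document}
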